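\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{The $3k-4$ Theorem in Arbitrary Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a theorem combining Kneser's theorem with Freiman's $3k-4$ theorem in an arbitrary abelian group $G$. Suppose $|A|\ge|B|$, $B-B$ generates $G$, and $|A+B|\le|A|+(1+\eta)|B|$ with $\eta<1$. Suppose also that $A+B$ omits at least $C|B|$ elements of $G$, where $C$ is an absolute constant. Then either $A$ and $B$ lie in parallel coset progressions of optimal length, or $B$ is covered by $O(1/(1-\eta))$ cosets of a subgroup of order at most $2|B|$. For $A=B$ we obtain an exact description of sets with doubling below $3$, which proves a conjecture of Lev on cyclic groups. We also obtain a version for compact abelian groups, with a hypothesis of the form proposed by Griesmer. The proofs apply a linear form of Kneser's theorem to a general hyperplane section of the dual group.
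\end{abstract}

\maketitle

\section{Sumsets in abelian groups}\label{sec:intro}

Let $G$ be an abelian group. For $A,B\subseteq G$ we write $A+B:=\{a+b:a\in A,\ b\in B\}$, and $nA$ denotes the sum of $n$ copies of $A$. A nonempty set $S$ \emph{spans} $G$ if $S-S$ generates $G$. Given a finite subgroup $H$, an \emph{$H$-progression} of length $\ell$ and difference $g$ is a set $x+\{0,g,\dots,\ell g\}+H$. When $H$ is understood, $\bar S$ is the image of $S$ in $G/H$.

For finite nonempty $A$ and $B$, define $r$ by
\[
|A+B|=|A|+|B|+r.
\]
Kneser's theorem shows that in every abelian group a subgroup is responsible when $r<-1$. Freiman's $3k-4$ theorem, in its form for two sets \cite{LS,Sta}, shows that in $\Z$ a progression is responsible when $r\le\min\{|A|,|B|\}-4$. Griesmer \cite[Theorem 1.15]{Gri} treats both phenomena together in all compact abelian groups. He assumes that the sets have measure bounded below and that the excess is smaller than an unspecified constant. In \cite[\S13.2]{Gri} he asks for a version in which the excess may be a fraction $\eta<1$ of the size of the smaller set. Our first theorem covers the whole of Freiman's range, provided that $A+B$ leaves enough room in $G$.

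\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $A,B$ be finite nonempty subsets of an abelian group $G$, where $B$ spans $G$. If $G$ is finite, assume that
\begin{equation}\label{eq:room}
|B|\le 2|A|,\qquad r\le|B|,\qquad |G|-|A+B|\ge C|B|.
\end{equation}
Then there is a subgroup $H$ with $|H|\le|B|+r$ such that one of the following holds.
\begin{enumerate}
\item[(I)] $A$ and $B$ are contained in $H$-progressions with a common difference, whose lengths satisfy $\ell_A|H|\le|A|+r$ and $\ell_B|H|\le|B|+r$.
\item[(II)] For $X=A$ or for $X=B$,
\[
r\ge\bigl(|X+H|-|X|\bigr)+\min\{|A+H|,|B+H|\}-3|H|.
\]
\end{enumerate}
\end{theorem}

One normally takes $B$ to be the smaller set. The ratio $|A|/|B|$ may be arbitrarily large, and $A+B$ may have density close to $1$. From now on $C$ denotes this constant, which we enlarge when convenient.

\begin{remark}
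Equality holds in (I) when $A$ and $B$ are themselves progressions. It holds in (II) when $A=B=P\times H$, where $P\subseteq\Z^2$ consists of two parallel segments of lattice points on adjacent rows. Some lower bound on $|G|-|A+B|$ is necessary; see \cite[\S1]{Gry24} and \cite[\S13.1]{Gri}. If $B$ does not span $G$, then $A+B$ splits over the cosets of $\langle B-B\rangle$, and the pieces can be studied separately.
\end{remark}

Conclusion (II) says that $B$ occupies few cosets of $H$.

\begin{corollary}\label{cor:few}
In Theorem \ref{thm:main}, suppose $|B|\le2|A|$ and $r\le\eta\min\{|A|,|B|\}$, where $0\le\eta<1$. If (II) holds, then
\[
|H|\ge\frac{1-\eta}{3}\min\{|A|,|B|\},\qquad |\bar B|\le\frac{12}{1-\eta},\qquad |B+H|\le(12+16\eta)|B|.
\]
\end{corollary}

For a single set we can describe the second alternative exactly.

\begin{theorem}\label{thm:single}
Let $A$ be a finite set spanning an abelian group $G$, with $|2A|<3|A|$ and $|G|\ge C|A|$. Then there are a subgroup $H$ with $|H|\le|2A|-|A|$ and a set $P\subseteq G/H$ containing $\bar A$ such that
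\begin{equation}\label{eq:lev}
(|2P|-|P|)\,|H|\le|2A|-|A|,
\end{equation}
and either $P$ is an arithmetic progression, or $P=\bar A$ and $(2|P|-3)|H|\le|2A|-|A|$.

In particular, if $|2A|\le(3-\varepsilon)|A|$, then $P$ is an arithmetic progression or $|P|\le3/\varepsilon$.
\end{theorem}

Lev \cite[Conjecture 1.4]{LevC} conjectured that for each $\varepsilon>0$ there are $C_1$ and $C_2$ with the following property. If $A\subseteq\Z/n\Z$, $|A|<n/C_1$ and $|2A|<(3-\varepsilon)|A|$, then $A$ lies in a set $P$ of cosets of a proper subgroup $H$ such that \eqref{eq:lev} holds, $|2P|/|P|\le|2A|/|A|$, and $P$ is a progression or $|P|\le C_2$. (We count $P$ and $2P$ modulo $H$.) The ratio inequality follows from \eqref{eq:lev}, and the conjecture is trivial if $A$ does not span. So Theorem \ref{thm:single} proves the conjecture, for all abelian groups, with $C_2=3/\varepsilon$ and with $C_1$ independent of $\varepsilon$.

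Next is the version for compact groups. Here $m$ is Haar probability measure and $\T=\mathbb R/\Z$.

\begin{theorem}\label{thm:compact}
Let $0\le\eta<1$. Let $A,B$ be compact subsets of a compact abelian group $G$ with $m(A)\ge m(B)>0$, where $B$ lies in no coset of a proper open subgroup. Suppose that
\[
m(A+B)=m(A)+m(B)+\delta,\qquad \delta\le\eta\,m(B),\qquad 1-m(A+B)>C\,m(B).
\]
Then one of the following holds.
\begin{enumerate}
\item[(I)] There is a nonzero continuous homomorphism $\tau:G\to\T$ such that $\tau(A)$ and $\tau(B)$ lie in intervals of lengths $m(A)+\delta$ and $m(B)+\delta$.
\item[(II)] $B$ meets at most $12/(1-\eta)$ cosets of an open subgroup $H$, and $m(B+H)\le28\,m(B)$.
\end{enumerate}
\end{theorem}

In the terminology of \cite{Gri}, conclusion (I) places $A$ and $B$ in parallel Bohr intervals or in parallel $N$-cyclic progressions. Their measures exceed those of $A$ and $B$ by at most $\delta$ in the first case and $\delta+1/N$ in the second. No lower bound on $m(B)$ is assumed.

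Exchanging a summand with the complement of the sumset gives a result on sumsets that nearly cover the group.

\begin{corollary}\label{cor:cover}
Let $G$ be finite and suppose $S:=G\setminus(A+B)$ spans $G$. If $r\le\eta|S|$ with $0\le\eta<1$, and $|A|,|B|\ge C|S|$, then there is a subgroup $H$ with $|H|\le2|S|$ such that either $S$ meets at most $12/(1-\eta)$ cosets of $H$, or $A+B$ contains an $H$-progression with at least $|A|+|B|-|H|$ elements.
\end{corollary}

The closest earlier results concern the case $A=B$. For sparse subsets of cyclic groups, Deshouillers and Freiman \cite{DF} determined the structure up to doubling $2.04$, and Lev \cite{LevC} reached $9/4$. In \cite{LevT} Lev showed that a set with doubling below $3(1-\varepsilon)$ lies in a short coset progression or in fewer than $1/\varepsilon$ cosets of a finite subgroup. That dichotomy gives no information in a finite group, and it does not provide \eqref{eq:lev} in its second case. For distinct summands in $\Z/p\Z$, see \cite[Theorem 21.8]{GryB} and \cite{Gry24}; our results are intended for groups that do have subgroups.

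The constant $C$ is effective but very large. We do not treat the range in which $|A|$, $|B|$ and $|G|-|A+B|$ are all comparable to $|G|$. In particular, we do not prove the $3k-4$ conjecture modulo a prime.

\section{Outline of proofs}

The argument has three parts.

\smallskip\noindent\textbf{Part 1.} We treat infinite groups (\S\S\ref{sec:sections}--\ref{sec:infinite}). The main case is $G=\Z\oplus K$ with $K$ finite. Here $\C[G]$ is the ring of regular functions on a curve with $|K|$ components. We restrict the span of $A+B$ to the zeros of a general element $s$ of the span of $A$, and apply a linear form of Kneser's theorem there. Since $s$ is general, the stabilizer in that theorem has only two possible forms, and these give (I) and (II).

\smallskip\noindent\textbf{Part 2.} We show that under \eqref{eq:room} the pair $A,B$ can be lifted to an infinite group without changing $|A+B|$ (\S\ref{sec:lift}). When $|A|$ is much larger than $|B|$, this step itself uses Part 1.

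\smallskip\noindent\textbf{Part 3.} We combine the first two parts (\S\ref{sec:proofs}) and pass to compact groups by sampling (\S\ref{sec:compact}).

\smallskip
Part 1 adapts Castelnuovo's method of general hyperplane sections, and the uniform position principle of Harris \cite[Chapter III]{ACGH}, to a reducible curve. The reduction modulo the diameter used in \cite{LS} corresponds to taking $s$ to be a binomial. The relation between Freiman's theorem, curves and linear versions of Kneser's theorem was developed in \cite{BCZ}. Part 2 is a rectification argument in the spirit of \cite{GRrect}.

\section{Summary of known results}

\begin{theorem}[Kneser \cite{Kne}]\label{thm:kneser}
If $A,B$ are finite nonempty subsets of an abelian group and $H$ is the stabilizer of $A+B$, then $|A+B|\ge|A+H|+|B+H|-|H|$.
\end{theorem}

If $B$ spans $G$ and $A+B\ne G$, then $B$ meets at least two cosets of $H$. Hence
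\begin{equation}\label{eq:olson}
|A+B|\ge|A|+\tfrac12|B|\qquad\text{whenever $B$ spans $G$ and $A+B\ne G$.}
\end{equation}

\begin{theorem}[Pl\"unnecke; see \cite{Pet}]\label{thm:plun}
If $A,B$ are finite and nonempty and $|A+B|\le\alpha|A|$, then some nonempty $A'\subseteq A$ satisfies $|A'+jB|\le\alpha^j|A'|$ for all $j\ge1$.
\end{theorem}

\begin{theorem}[Green and Ruzsa \cite{GR}; see also \cite{TV}]\label{thm:GR}
For each $\alpha$ there is $f(\alpha)$ with the following property. Every finite nonempty set $S$ in an abelian group with $|2S|\le\alpha|S|$ is contained in a set
\[
H_0+\{x_0+n_1g_1+\dots+n_dg_d:0\le n_i<L_i\},
\]
where $H_0$ is a finite subgroup, $d\le f(\alpha)$, and $|H_0|L_1\cdots L_d\le f(\alpha)|S|$.
\end{theorem}

For a finite set $T$ and subspaces $U,U'\subseteq\C^T$, let $UU'$ be the span of the pointwise products. The \emph{stabilizer} of a subspace $N$ is $\{u\in\C^T:uN\subseteq N\}$. It is a subalgebra of $\C^T$ containing the constants, so it consists of the functions that are constant on each part of some partition of $T$. We call these parts the \emph{blocks} of $N$. The space $N$ is the direct sum of its restrictions to the blocks, and each restriction has a single block. The following linear form of Kneser's theorem is due to Mirandola and Z\'emor \cite{MZ}, following \cite{HLX}.

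\begin{theorem}\label{thm:linear}
Suppose $U,U'\subseteq\C^T$ each contain a nowhere vanishing function, and $UU'$ has a single block. Then $\dim UU'\ge\dim U+\dim U'-1$.
\end{theorem}

\section{General hyperplane sections}\label{sec:sections}

For this section fix $G=\Z\oplus K$ with $K$ finite, and let $\lambda:G\to\Z$ be the projection. Fix a finite set $X$ spanning $G$, and put $\ell:=\max\lambda(X)-\min\lambda(X)\ge1$.

The group $\wh G:=\operatorname{Hom}(G,\C^\times)$ is a disjoint union of copies $\wh G_\chi$ of $\C^\times$, indexed by the characters $\chi$ of $K$. The group algebra $\C[G]$ is its ring of regular functions, a product of $|K|$ Laurent polynomial rings. For finite $S\subseteq G$, let $V_S\subseteq\C[G]$ be the linear span of $S$. Then $\dim V_S=|S|$ and $V_SV_{S'}=V_{S+S'}$. Translation by an element of $\wh G$ multiplies each group element by a scalar, so it preserves every $V_S$.

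A statement holds for \emph{general} $s$ if it holds on a nonempty Zariski open subset of $V_X$. On each component, $V_X$ restricts to the span of the monomials with exponents in $\lambda(X)$. There are at least two of these, so a double zero at a given point imposes two independent linear conditions. Hence on each component a general $s$ has nonzero extreme coefficients and exactly $\ell$ zeros, all simple. We consider only such $s$, and write $Z=Z(s)$ for the zero set. Thus $|Z|=\ell|K|$, multiplication by $s$ is injective, and a function in $\C[G]$ vanishes on $Z$ if and only if it is divisible by $s$.

For finite nonempty $S\subseteq G$ and $j\ge0$, define
\[
W_j(S):=\{w\in\C[G]:s^jw\in V_S\},\qquad M_j(S):=W_j(S)|_Z\subseteq\C^Z .
\]
Comparing exponents on each component shows that $W_j(S)$ lies in a finite-dimensional space independent of $s$, and that
\begin{equation}\label{eq:degree}
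W_j(S)=0\quad\text{if}\quad j\ell>\max\lambda(S)-\min\lambda(S).
\end{equation}
The kernel of the restriction map $W_j(S)\to M_j(S)$ is $sW_{j+1}(S)$, so
\begin{equation}\label{eq:dims}
\dim W_j(S)=\dim M_j(S)+\dim W_{j+1}(S).
\end{equation}

\begin{lemma}\label{lem:uniform}
Let $\chi,\chi'$ be characters of $K$.
\begin{enumerate}
\item[(i)] Consider a constructible property of pairs $(s,\gamma)$. Either it holds for general $s$ and all $\gamma\in Z\cap\wh G_\chi$, or it fails for general $s$ and all such $\gamma$.
\item[(ii)] The same is true for a constructible property of triples $(s,\gamma,\gamma')$, where $\gamma\in Z\cap\wh G_\chi$, $\gamma'\in Z\cap\wh G_{\chi'}$ and $\gamma\ne\gamma'$.
\end{enumerate}
If the property is invariant under translation by $\wh G$, then the alternative that occurs is independent of $\chi$ in (i), and depends only on $\chi'/\chi$ in (ii).
\end{lemma}

\begin{proof}
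Evaluations at distinct points $\gamma,\gamma'$ are linearly independent on $V_X$. Otherwise $\gamma'/\gamma$ would be constant on $X$, and hence trivial, because $X$ spans. So the triples with $s(\gamma)=s(\gamma')=0$ form a vector bundle of rank $|X|-2$ over an irreducible surface. This is an irreducible variety of dimension $|X|$. A constructible subset of it, or else the complement of that subset, has dimension less than $|X|$, and so its projection misses a general $s$. This proves (ii). For (i), the pairs form a vector bundle of rank $|X|-1$ over $\wh G_\chi$, and the same argument applies. Translations permute these varieties isomorphically, which gives the last assertion.
\end{proof}

We apply this only to properties of the spaces $M_j(S)$ and their products. These are given by first-order formulas over $\C$, since $|Z|$ is fixed and the $W_j(S)$ lie in fixed finite-dimensional spaces. They are therefore constructible, by Chevalley's theorem. They are also invariant under translation.

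\begin{lemma}\label{lem:derivative}
For general $s$ the following hold.
\begin{enumerate}
\item[(i)] $M_0(X)M_{j+1}(S)\subseteq M_j(S)$.
\item[(ii)] If $W_j(S)\ne0$, then $M_j(S)$ contains a nowhere vanishing function.
\item[(iii)] $\dim M_0(S)\ge\min\{|S|,\dim M_0(X)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $W_{j+1}(S)$ is the kernel of a linear map depending polynomially on $s$. On the open set where this map has maximal rank, the kernels form a vector bundle. So given $w\in W_{j+1}(S)$ and $f\in V_X$, there is a holomorphic family $w(t)$ near $t=0$ with $w(0)=w$ and $(s+tf)^{j+1}w(t)\in V_S$. Differentiating at $t=0$ gives
\[
(j+1)fw+sw'(0)\in W_j(S).
\]
Now restrict to $Z$.

(ii) Let $J$ be the largest index with $W_J(S)\ne0$. Then $M_J(S)\ne0$ by \eqref{eq:dims}. By Lemma \ref{lem:uniform}(i), $M_J(S)$ does not vanish identically at any point of $Z$, so it contains a nowhere vanishing function. Elements of $X$ vanish nowhere, so (i) gives the claim for all $j\le J$.

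(iii) If $W_1(S)=0$, then $\dim M_0(S)=|S|$. Otherwise apply (i) and (ii) to $M_1(S)$.
\end{proof}

For $H\le K$, let $H^\perp\le\wh G$ be the annihilator of $H$. It is the dual of $G/H=\Z\oplus K/H$, and it has $|H|$ cosets. Restriction to $H^\perp$ maps $V_S$ onto $V_{\bar S}$. In particular it takes a general $s\in V_X$ to a general $\bar s\in V_{\bar X}$, and $Z\cap H^\perp=Z(\bar s)$. The set $\bar X$ spans $G/H$, so everything above applies to it. We write $W_j(\bar S)$ and $M_j(\bar S)$ for the spaces formed with $\bar s$. Thus $M_0(\bar S)$ is the restriction of $M_0(S)$ to $Z\cap H^\perp$.

\begin{lemma}\label{lem:blocks}
Suppose that for general $s$ the space $M:=M_j(S)$ is nonzero and $N:=M_0(X)M$ is not all of $\C^Z$. Then there is a subgroup $H\le K$ such that, for general $s$, the blocks of $N$ are the intersections of $Z$ with the cosets of $H^\perp$. Moreover $|\bar X|\ge3$, and on every block $T$,
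\[
\dim M_0(X)|_T=|\bar X|-1,\qquad \dim N|_T\ge\dim M|_T+|\bar X|-2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:derivative}(ii), $N$ contains a nowhere vanishing function. Since $N\ne\C^Z$, some block contains distinct points $\gamma\in\wh G_\chi$ and $\gamma'\in\wh G_{\chi'}$. Apply Lemma \ref{lem:uniform}(ii) to the property of lying in the same block. It shows that all of $Z\cap\wh G_\chi$ lies in the block of $\gamma'$. By translation, each of the sets $Z\cap\wh G_\psi$ lies in a single block. The blocks therefore induce a partition of the dual of $K$, and this partition is invariant under translation. So it is the partition into cosets of a subgroup, which is the annihilator of some $H\le K$.

If $|\bar X|=2$, then $G/H$ is cyclic, so $H=K$ and $\ell=1$. The blocks would be single points, contrary to $N\ne\C^Z$. Hence $|\bar X|\ge3$.

Let $T=Z\cap H^\perp$. By Lemma \ref{lem:derivative}(i), every function in $M_1(\bar X)$ stabilizes $M_0(\bar X)$, and hence stabilizes $N|_T=M_0(\bar X)\cdot M|_T$. It is therefore constant. Also $W_2(\bar X)=0$ by \eqref{eq:degree}, and $1\in W_1(\bar X)$. So $\dim W_1(\bar X)=1$, and \eqref{eq:dims} gives $\dim M_0(\bar X)=|\bar X|-1$. By translation, the dimension is the same on the other blocks when $s$ is general. The final inequality is Theorem \ref{thm:linear}.
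\end{proof}

\section{Sumsets in infinite groups}\label{sec:infinite}

\begin{proposition}\label{prop:infinite}
Let $X,Y$ be finite nonempty subsets of an infinite abelian group $G$, where $X$ spans $G$. Put $\beta:=|X+Y|-|Y|$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $G\cong\Z\oplus K$ with $K$ finite, and the image of $X$ in $\Z$ has diameter $\ell\ge1$ with $\ell|K|\le\beta$.
\item[(b)] $|X||Y|\le3\beta^2$, and there is a subgroup $H$ with $|H|\le\beta$ such that
\begin{equation}\label{eq:b}
\beta\ge|X+H|+\min\{|X+H|,|Y+H|\}-3|H|.
\end{equation}
If $Y=X$ and $\beta<2|X|$, then $H$ also satisfies
\begin{equation}\label{eq:bsingle}
\max\{|2\bar X|-|\bar X|,\ 2|\bar X|-3\}\cdot|H|\le\beta .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $G=\Z^d\oplus K$ with $K$ finite. If $d\ge2$, map $G$ onto $\Z\oplus K$ by
\[
(n,x)\mapsto(n_1+Ln_2+\dots+L^{d-1}n_d,\ x).
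\]
For large $L$ this map is injective on $X+Y+K$, and the image of $X$ has diameter greater than $\beta$ in the first coordinate. Then (a) fails for the images, and (b) for the images implies (b) for $X$ and $Y$. So we may assume $d=1$ and use the notation of \S\ref{sec:sections}, with $s\in V_X$ general.

Put $h_j:=\dim M_j(X+Y)$. Since $V_Y\subseteq W_1(X+Y)$, equation \eqref{eq:dims} gives
\begin{equation}\label{eq:h}
h_0\le\beta,\qquad h_1+h_2+\dots=\dim W_1(X+Y)\ge|Y|.
\end{equation}
If $M_0(X+Y)=\C^Z$, then $h_0=\ell|K|$ and (a) holds. Assume from now on that $h_0<|Z|$.

\smallskip\noindent\textbf{Step 1: the bound on $|X||Y|$.} Let $J$ be the largest index with $h_J\ne0$. By Lemma \ref{lem:derivative}, the $h_j$ are nonincreasing. For $0\le j<J$, the space $M_0(X)M_{j+1}(X+Y)$ is contained in $M_j(X+Y)$, so it is not $\C^Z$. Let $H_j$ be the subgroup given by Lemma \ref{lem:blocks}, and let $k_j\ge3$ be the number of its cosets meeting $X$. Summing over the $|H_j|$ blocks gives
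\[
h_j\ge h_{j+1}+(k_j-2)|H_j|\ge h_{j+1}+\tfrac13|X| .
\]
Thus $J\le3h_0/|X|$, and \eqref{eq:h} yields $|Y|\le Jh_0\le3\beta^2/|X|$.

\smallskip\noindent\textbf{Step 2: the subgroup.} Apply Lemma \ref{lem:blocks} to $M=M_0(Y)$, so that $N=M_0(X+Y)$. Let $H$ be the resulting subgroup, and put $k:=|\bar X|$ and $h:=\dim M_0(\bar X+\bar Y)$. By translation, $N$ has dimension $h$ on every block. Hence
\begin{equation}\label{eq:hH}
h|H|=h_0\le\beta ,
\end{equation}
and in particular $|H|\le\beta$. Lemma \ref{lem:blocks}, together with Lemma \ref{lem:derivative}(iii) in $G/H$, gives
\[
h\ge k-2+\min\{|\bar Y|,k-1\}.
\]
This proves \eqref{eq:b}.

\smallskip\noindent\textbf{Step 3: the case $Y=X$.} We have $h\ge2k-3$, which accounts for the second term in \eqref{eq:bsingle}. For the first term we consider two cases.

\noindent\textbf{Case 1:} $h=2k-3$. The space $M_0(2\bar X)=M_0(\bar X)M_0(\bar X)$ has a single block. By two applications of Lemma \ref{lem:derivative}(i), it is stabilized by $M_2(2\bar X)$, so $\dim M_2(2\bar X)\le1$. Since $W_3(2\bar X)=0$, we get
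\[
\dim M_1(2\bar X)\ge\dim W_1(2\bar X)-1.
\]
Now $M_1(2\bar X)\supseteq M_0(\bar X)$, so Lemma \ref{lem:derivative}(i) shows that $M_0(\bar X)M_1(2\bar X)=M_0(2\bar X)$. Theorem \ref{thm:linear} then gives
\[
2k-3=h\ge k+\dim W_1(2\bar X)-3.
\]
So $\dim W_1(2\bar X)\le k$, and \eqref{eq:dims} implies $|2\bar X|-|\bar X|\le h$. We are done by \eqref{eq:hH}.

\noindent\textbf{Case 2:} $h\ge2k-2$. Then $2(k-1)|H|\le\beta<2|X|$, so $|X+H|-|X|<|H|$. Let $X_1,\dots,X_k$ be the nonempty intersections of $X$ with cosets of $H$. For $i\ne j$ we have $|X_i|+|X_j|>|H|$, so $X_i+X_j$ is a whole coset. Any other coset meeting $2X$ contains a set $2X_i$, and so omits at most $|H|-|X_i|$ elements. Different cosets correspond to different $i$. Therefore
\[
|2X+H|-|2X|\le|X+H|-|X|,
\]
which rearranges to $(|2\bar X|-|\bar X|)|H|\le\beta$.
\end{proof}

\section{Lifting to an infinite group}\label{sec:lift}

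A \emph{lift} of the pair $A,B$ consists of maps $\varphi_A:A\to\Z$ and $\varphi_B:B\to\Z$ such that $\varphi_B$ is not constant and $\varphi_A(x)+\varphi_B(y)$ depends only on $x+y$. The graphs $\wt A,\wt B\subseteq G\oplus\Z$ of these maps satisfy $|\wt A+\wt B|=|A+B|$.

\begin{lemma}\label{lem:comparable}
For each $\alpha$ there is $C(\alpha)$ with the following property. Let $G$ be finite and $B\subseteq S\subseteq G$, where $B$ spans $G$, $|2S|\le\alpha|S|$ and $|G|>C(\alpha)|S|$. Then there is a map $\varphi:S\to\Z$, not constant on $B$, such that $\varphi(x)+\varphi(y)$ depends only on $x+y$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:GR}. For each $x\in S$ choose a vector $n(x)\in\Z^d$ of coefficients representing it modulo $H_0$. Let $\Lambda\le\Z^d$ be generated by the vectors
\[
n(x)+n(y)-n(x')-n(y')\qquad(x,y,x',y'\in S,\ x+y=x'+y').
\]
Suppose some $n(y)-n(y')$ with $y,y'\in B$ has infinite order modulo $\Lambda$. Then we obtain $\varphi$ by composing $n$ with a suitable homomorphism $\Z^d/\Lambda\to\Z$.

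Otherwise, consider the homomorphism $\Z^d\to G/H_0$ given by the $g_i$. It vanishes on $\Lambda$, and since $B$ spans, it maps the torsion subgroup of $\Z^d/\Lambda$ onto $G/H_0$. Choose a maximal linearly independent set of the generators of $\Lambda$. The order of the torsion subgroup divides each maximal minor of the matrix they form. Each generator has $i$th coordinate at most $2L_i$ in absolute value, so this order is at most $d!\,2^dL_1\cdots L_d$. Hence $|G|\le d!\,2^df(\alpha)|S|$, which is impossible if $C(\alpha)$ is large.
\end{proof}

\begin{proposition}\label{prop:lift}
If $G$ is finite, $B$ spans $G$, and \eqref{eq:room} holds with $C$ sufficiently large, then $A,B$ has a lift.
\end{proposition}

\begin{proof}
Translate so that $0\in B$. Put $b:=|B|$ and $D:=A+B$. Then $A\subseteq D$ and $|D\setminus A|\le2b$.

First suppose $|A|\le16000\,b$. Then $|D|\le16002\,b$ and $|D|\le5|A|$, so Theorem \ref{thm:plun} bounds $|2A|$ and $|2B|$ by absolute multiples of $b$. Lemma \ref{lem:comparable}, applied to $S=A\cup B$, gives a lift. We may therefore assume $|A|>16000\,b$.

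\smallskip\noindent\textbf{Step 1: $B$ has linear growth.} Let $A'$ be given by Theorem \ref{thm:plun} with $\alpha=1+2b/|A|$. For $1\le j\le8000$ we have $\alpha^j\le1+4jb/|A|$, so
\[
|A'+jB|\le|A'|+4jb<|G|.
\]
Applying \eqref{eq:olson} to $A'$ and $jB$ gives $|jB|\le8jb$. Applying it to the successive multiples of $B$ gives $|jB|\ge jb/2$. Since $|4000B|\le32000\,b$, there is a $j$ with $2000\le j<4000$ such that $Y:=jB$ satisfies
\[
|Y+B|-|Y|\le16b,\qquad 1000\,b\le|Y|\le32000\,b,\qquad|2Y|\le64|Y|.
\]

\smallskip\noindent\textbf{Step 2: $B$ lies in a short progression.} Apply Lemma \ref{lem:comparable} with $S=Y$, and normalize so that $\varphi(0)=0$. Let $\wt B\subseteq\wt Y$ be the graphs of $\varphi$ over $B$ and $Y$, and let $\wt G\le G\oplus\Z$ be the infinite group generated by $\wt B$. We have $\varphi(x+y)=\varphi(x)+\varphi(y)$ whenever $x,y,x+y\in Y$, so $\wt Y\subseteq\wt G$.

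Apply Proposition \ref{prop:infinite} with $\wt B$ as the spanning set and $\wt Y$ as the other summand. As $1000>3\cdot16^2$, alternative (a) holds. So there is a surjection $\lambda:\wt G\to\Z$ with finite kernel $K$ such that $\lambda(\wt B)$ has diameter $\ell\ge1$ and $\ell|K|\le16b$.

The projection $\pi:\wt G\to G$ is surjective, and it is injective on $K$. Hence $\lambda$ induces a surjection $\bar\lambda:G\to\Z/n\Z$, where $n\Z=\lambda(\ker\pi)$ and $n=|G|/|K|>\ell$.

Suppose $\bar\lambda(A)$ omits $\ell$ consecutive residues. Represent $\bar\lambda(A)$ in an interval of $n-\ell$ integers, and represent $\bar\lambda(B)$ by $\lambda(\wt B)$. The sums of these representatives lie in an interval of $n$ integers, so they are determined by their residues. This is a lift. It remains to rule out the possibility that
\begin{equation}\label{eq:nocut}
\text{$\bar\lambda(A)$ meets every set of $\ell$ consecutive residues.}
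\end{equation}

\smallskip\noindent\textbf{Step 3: short translations move $D$ very little.} Let
\[
E:=\pi\bigl(\{t\in\wt G:|\lambda(t)|\le3\ell\}\bigr),
\]
so that $|E|\le7\ell|K|\le112\,b$. Choose $g\in\wt B-\wt B$ with $\lambda(g)=\ell$. The group $\wt G/\langle g\rangle$ has order $\ell|K|\le16b$. The image of $\wt B$ spans it and has at least $b/2$ elements. By \eqref{eq:olson}, the image of $64\wt B$ is the whole quotient. So each $t\in\wt G$ with $|\lambda(t)|\le3\ell$ can be written as $u+ig$ with $u\in64\wt B$ and $|i|\le67$. It follows that $E\subseteq131(B-B)$.

For $y,y'\in B$ we have $|(A+y)\setminus(A+y')|\le|D|-|A|\le2b$. By the triangle inequality, $|(D+t)\setminus A|\le264\,b$ for every $t\in E$. Therefore the set
\[
\Omega:=\{(u,v)\in D\times(G\setminus A):v-u\in E\}
\]
has at most $112\cdot264\,b^2<30000\,b^2$ elements.

\smallskip\noindent\textbf{Step 4: counting.} Assume \eqref{eq:nocut}. For each $z\notin D$ choose $x\in A$ with $\bar\lambda(z-x)\in\{0,\dots,\ell-1\}$. The $b^2$ pairs $(x+y,\,z-y')$ with $y,y'\in B$ belong to $\Omega$. A given pair $(u,v)$ arises from at most $b$ values of $z$, since $z\in v+B$. Thus $b\,|G\setminus D|\le|\Omega|$, and $|G\setminus D|<30000\,b$. This contradicts \eqref{eq:room} when $C\ge30000$.
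\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:single}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate so that $0\in A\cap B$. If $G$ is infinite, put $\wt A=A$, $\wt B=B$ and $\wt G=G$. If $G$ is finite, take a lift from Proposition \ref{prop:lift} with $\varphi_A(0)=\varphi_B(0)=0$, and let $\wt G\le G\oplus\Z$ be generated by $\wt A\cup\wt B$. In both cases $\wt B$ generates an infinite group.

The projection $\wt G\to G$ is injective on finite subgroups, and it can only decrease $|\wt A+H|$ and $|\wt B+H|$. So it suffices to prove (I) or (II) in $\wt G$, and we drop the tildes.

We use the following observation. Let $X,Y$ be $A,B$ in either order, and suppose $X$ does not span $G$. Then $Y$ meets at least two cosets of $\langle X\rangle$, because $A\cup B$ generates $G$. Split $Y$ into its intersections $Y_i$ with these cosets. The sets $X+Y_i$ are disjoint, and Theorem \ref{thm:kneser} gives finite subgroups $H_i$ with
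\[
|X+Y_i|\ge|Y_i|+|X+H_i|-|H_i|.
\]
Taking for $H$ the $H_i$ that minimizes $|X+H_i|-|H_i|$, we get
\begin{equation}\label{eq:split}
|X+Y|-|Y|\ge2\bigl(|X+H|-|H|\bigr).
\end{equation}
This implies (II).

Suppose $B$ does not span $G$, and apply \eqref{eq:split} with $X=B$. The set $B$ meets at least two cosets of $H$, so $|H|\le|B|+r$, and we are done.

Suppose $B$ spans $G$, and apply Proposition \ref{prop:infinite} with $X=B$ and $Y=A$. Here $\beta=|B|+r$, and alternative (b) gives (II). In alternative (a) we have $G\cong\Z\oplus K$, and $B$ lies in a $K$-progression with $\ell_B|K|\le|B|+r$. In particular every finite subgroup of $G$ has order at most $|B|+r$. If $A$ does not span $G$, then \eqref{eq:split} with $X=A$ gives (II). If $A$ spans $G$, apply Proposition \ref{prop:infinite} with $X=A$ and $Y=B$. Alternative (b) gives (II), and alternative (a) gives (I) with $H=K$.
\end{proof}

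\begin{proof}[Proof of Theorem \ref{thm:single}]
After enlarging $C$, condition \eqref{eq:room} holds for the pair $A,A$ when $G$ is finite. In a lift of this pair the two maps differ by a constant, since $x+y=y+x$. So, as above, we obtain a single set $\wt A$ spanning an infinite group $\wt G$, with $|2\wt A|=|2A|$.

Apply Proposition \ref{prop:infinite} with $X=Y=\wt A$. In alternative (a), take $H=K$ and let $\wt P\subseteq\wt G/K\cong\Z$ be the smallest interval containing the image of $\wt A$. Then $|2\wt P|-|\wt P|=\ell$. In alternative (b), let $\wt P$ be the image of $\wt A$ in $\wt G/H$ and use \eqref{eq:bsingle}. In both cases the conclusion holds in $\wt G$.

Let $P$ be the image of $\wt P$ in $G/H$. Then $|P|\le|\wt P|$. Since $2\wt P$ contains a translate of $\wt P$, the projection identifies at least as many elements of $2\wt P$ as of $\wt P$. That is, $|2P|-|P|\le|2\wt P|-|\wt P|$. So the conclusion holds in $G$.

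Finally, if $(2|P|-3)|H|\le(2-\varepsilon)|A|\le(2-\varepsilon)|P||H|$, then $|P|\le3/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:few}]
Let $\mu:=\min\{|\bar A|,|\bar B|\}$. By (II),
\[
\min\{|A|,|B|\}\le\mu|H|\le r+3|H|.
\]
This gives the bound on $|H|$. It also gives $(\mu-3)|H|\le\eta\mu|H|$, so $\mu\le3/(1-\eta)$. Some coset of $H$ contains at least $|A|/|\bar A|$ elements of $A$, and hence
\[
|\bar B|\,|A|/|\bar A|\le|A+B|\le4|A|.
\]
Thus $|\bar B|\le4\mu$, and $|B+H|\le4(r+3|H|)\le(12+16\eta)|B|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
The set $B-S$ is disjoint from $-A$, so $|B-S|\le|G|-|A|=|B|+|S|+r$. Theorem \ref{thm:main} therefore applies to the pair $B,-S$. If (II) holds, use Corollary \ref{cor:few}. If (I) holds, then $S$ lies in an $H$-progression with at most $|S|+r+|H|$ elements. Its difference generates $G/H$, since $S$ spans. Its complement is then an $H$-progression contained in $A+B$, of the required size.
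\end{proof}

\section{Proof of Theorem \ref{thm:compact}}\label{sec:compact}

Choose $\eta'\in(\eta,1)$ so that $12/(1-\eta')$ and $12/(1-\eta)$ have the same integer part, and let $\varepsilon>0$ be small. Every neighborhood of $0$ in $G$ contains a closed subgroup whose quotient has the form $\T^d\times F$ with $F$ finite. By outer regularity we can choose a quotient map $\pi:G\to\T^d\times F$ and sets $A',B'\subseteq\T^d\times F$ with the following properties.
\begin{itemize}
\item $A'$ and $B'$ are finite disjoint unions of half-open cubes, and their interiors contain $\pi(A)$ and $\pi(B)$.
\item The measures of $A'$, $B'$ and $A'+B'$ exceed those of $A$, $B$ and $A+B$ by less than $\varepsilon$.
\end{itemize}

For a large prime $q$, let $G_q:=(\frac1q\Z/\Z)^d\times F$, $A_q:=A'\cap G_q$ and $B_q:=B'\cap G_q$. As $q\to\infty$, the densities of $A_q$ and $B_q$ in $G_q$ tend to the measures of $A'$ and $B'$. The density of $A_q+B_q$ is at most the measure of $A'+B'$ plus $o(1)$. The set $B_q$ spans $G_q$, because $B'$ contains a cube and the image of $B$ spans $F$. So for small $\varepsilon$ and large $q$, Theorem \ref{thm:main} and Corollary \ref{cor:few} apply to $A_q,B_q$, with $\eta'$ in place of $\eta$.

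\smallskip\noindent\textbf{Case 1:} for some small $\varepsilon$, conclusion (II) of Theorem \ref{thm:main} holds for arbitrarily large $q$. By Corollary \ref{cor:few}, the index of the subgroup is bounded independently of $q$. For large $q$ the subgroup therefore has the form $(\frac1q\Z/\Z)^d\times F_0$ with $F_0\le F$. Put $H:=\pi^{-1}(\T^d\times F_0)$. Then $B$ meets at most $12/(1-\eta)$ cosets of $H$, and
\[
m(B+H)\le(12+16\eta')(m(B)+2\varepsilon)\le28\,m(B).
\]

\smallskip\noindent\textbf{Case 2:} for every small $\varepsilon$, conclusion (I) holds for all large $q$. The quotient of $G_q$ by the subgroup is cyclic, and is generated by the common difference. So there is a nonzero homomorphism $\tau_q:G_q\to\T$ mapping $A_q$ and $B_q$ into intervals of lengths $m(A)+\delta+2\varepsilon$ and $m(B)+\delta+2\varepsilon$. The second length is less than $1/3$, so
\[
\Bigl|\sum_{y\in B_q}e^{2\pi i\tau_q(y)}\Bigr|\ge\tfrac12|B_q|.
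\]
Write $\tau_q(x,f)=k\cdot x+\psi(f)$, where $k\in\Z^d$ and $|k_i|\le q/2$. If $k_i\ne0$, each cube of $B'$ contributes at most $|G_q|/(2|k_i|)$ to the sum. Hence $k$ is bounded independently of $q$, and we may pass to a subsequence on which $k$ and $\psi$ are constant.

Letting $q\to\infty$ gives a nonzero continuous homomorphism $\tau:G\to\T$ mapping $A$ and $B$ into closed intervals of the lengths above. It satisfies
\[
\Bigl|\int_Be^{2\pi i\tau}\,dm\Bigr|\ge\tfrac12m(B).
\]
By Parseval's identity, only finitely many homomorphisms satisfy this inequality. One of them occurs for arbitrarily small $\varepsilon$, and it satisfies (I). \qed

\section{Questions}

\subsection{The constant $C$} Proposition \ref{prop:infinite} has sharp constants in (a) and in \eqref{eq:b}, and the size of $C$ comes entirely from \S\ref{sec:lift}. Can the last condition in \eqref{eq:room} be replaced by $|G|-|A+B|\ge r+O(|H|)$? For $G=\Z/p\Z$ this is essentially the $3k-4$ conjecture; see \cite[Conjecture 1.2]{Gry24}.

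\subsection{Distinct summands} Is there an analogue of \eqref{eq:lev} for two sets? Specifically, suppose $r<\min\{|A|,|B|\}$. Can one find sets $P\supseteq\bar A$ and $Q\supseteq\bar B$, each a progression or equal to the image of the corresponding set, such that
\[
(|P+Q|-|P|)|H|\le|A+B|-|A|\quad\text{and}\quad(|P+Q|-|Q|)|H|\le|A+B|-|B|,
\]
with $|H|\le|B|+r$ as in Theorem \ref{thm:main}?

\subsection{Nonabelian groups} The argument of \S\ref{sec:sections} depends on viewing $\C[G]$ as a ring of functions. Does Proposition \ref{prop:infinite} have a counterpart in virtually cyclic groups, with irreducible representations in place of characters?

\end{document}
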